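\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\title[Logarithmic bounds for the cubic NLS]{Logarithmic Sobolev growth and uniform regularity for the three-dimensional cubic Schr\"odinger equation of either sign}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Consider a solution of the focusing or defocusing cubic Schr\"odinger equation on $\R^3$, possibly with a trapping potential, that stays bounded in $H^{s_0}$ for some $s_0>\frac12$. We prove that its higher Sobolev norms grow at most like a power of $\log t$, that for smooth data all its derivatives are bounded in $L^\infty$ uniformly in time, and that its weak limits at infinite time are Gevrey functions. Neither symmetry nor scattering is assumed. In the defocusing case we also obtain almost conservation of the energy for exponentially long times, for small $H^s$ perturbations of smooth data and every $s>\frac12$. The proof is an induction on frequency with a stretched exponential gain.
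\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background}
This paper concerns the equation
\begin{equation}\label{eq:NLS}
 (\ii\partial_t+\Delta)u=Vu+\mu|u|^2u,\qquad u(0)=u_0,\qquad x\in\R^3,
\end{equation}
where $\mu=1$ (defocusing) or $\mu=-1$ (focusing), and $V(x)$ is a smooth real decaying potential, possibly zero. The critical regularity is $\frac12$, and the problem is locally well posed in $H^s$ for $s>\frac12$, with a lifespan depending on the norm of the datum \cite{CW,Caz}. The mass and energy
\[
 M(u)=\int|u|^2\dd x,\qquad
 E(u)=\int\Big(\frac12|\nabla u|^2+\frac12V|u|^2+\frac\mu4|u|^4\Big)\dd x
\]
are conserved when they are finite. At any other regularity one must estimate, over long times, how much is exchanged between low and high frequencies.

For $\mu=1$ and $V=0$ this exchange is now well understood. Ginibre and Velo \cite{GV} proved scattering in $H^1$. The $I$-method \cite{CKSTT04} extended it to $s>\frac45$, Dodson \cite{Dod} reached every $s>\frac12$ for radial data, and Su and Zhao \cite{SZ} removed the symmetry. See \cite{Wang,MMSZ} for other dimensions and powers. These results use Morawetz estimates, which limit the total amount of nonlinear interaction.

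No such limit exists when $\mu=-1$ or when $V$ has bound states, since solitary waves interact with themselves forever. Whether higher Sobolev norms stay bounded in non-scattering situations is a question going back to Bourgain \cite{B96,B00}. The general bounds known to us are polynomial in time, by the methods of Bourgain \cite{B96}, Staffilani \cite{St} and Colliander, Delort, Kenig and Staffilani \cite{CDKS}. Below the energy space, orbital stability of ground states has likewise been proved on polynomial time scales \cite{CKSTT03}. For \emph{radial} $H^1$-bounded solutions of the focusing equation on $\R^3$, Tao \cite{T04} showed that the non-radiative part is asymptotically smooth. His nonradial theory \cite{T07} requires dimension at least five. Subpolynomial and logarithmic bounds are known for \emph{linear} equations on the circle with time-dependent potentials \cite{B99,WMW}.

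\subsection{The long-time obstruction}
The inductions in \cite{Dod,SZ} bound a spacetime norm at frequency $H$ by a small multiple of the same norm at frequency $cH$. They start from a Morawetz bound. Without one, the starting bound on $[0,T]$ is a power of $T$. Even a gain of $H^{-c}$ at each step removes this loss only when $\log H\gtrsim\sqrt{\log T}$.

To reach frequencies that are powers of $\log T$, one needs a gain like $e^{-H^\theta}$. A large jump in frequency requires two high-frequency factors, so such a gain would follow if both factors were small at every time. They are not. The free evolution of the datum can refocus arbitrarily late, and the radiation emitted by the low frequencies accumulates in $L^2$. We show that the first effect is square summable in time, and that the second is invisible in $L^6+L^8$.

\subsection{Main results}
Fix a real even $\chi\in C_c^\infty(\R^3)$ that equals one on $[-1,1]^3$ and is supported in $[-2,2]^3$. Put $V^\kappa=\chi(D/\kappa)V$. We assume that, for some $K\ge2$,
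\begin{equation}\label{eq:V}
 \|V\|_1\le K,\qquad \|V-V^\kappa\|_1\le Ke^{-\kappa^{1/3}}\quad(\kappa\ge1).
\end{equation}
This holds for $V=0$, for Gaussians, and for compactly supported Gevrey functions of order less than $3$. There is no sign, size or spectral condition. A \emph{solution} on $[0,T]$ is a function in $C_tH^{s_0}_x\cap L^2_tL^6_x$ satisfying Duhamel's formula. We write $f_{>H}$ for the part of $f$ with frequency outside $[-H,H]^3$.

\begin{theorem}\label{thm:main}
Let $s\ge s_0>\frac12$ and $\theta=\frac{2s_0-1}{48(2s_0+3)}$. There is $C=C(s_0,s)$ with the following property. Let $T\ge1$, let $V$ satisfy \eqref{eq:V}, and let $u$ be a solution of \eqref{eq:NLS} on $[0,T]$, with either sign of $\mu$, such that $u_0\in H^s$ and
\begin{equation}\label{eq:K}
 \sup_{0\le t\le T}\|u(t)\|_{H^{s_0}}\le K.
\end{equation}
Then, for $0\le t\le T$,
\begin{align}
 \|u(t)\|_{H^s}&\le CK^C\Big(\|u_0\|_{H^s}+\big(\log(2+T)\big)^{(s-s_0)/\theta}\Big),\label{eq:growth}\\
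 \|\partial^\alpha u(t)\|_\infty&\le CK^C\big(1+\|u_0\|_{H^s}\big),\qquad |\alpha|<s-\tfrac32.\label{eq:Ck}
\end{align}
If \eqref{eq:K} holds for all $T$, then for every $H\ge1$,
\begin{equation}\label{eq:gevrey}
 \limsup_{t\to\infty}\|u_{>H}(t)\|_3\le CK^C\exp\Big(-\frac{H^\theta}{CK^C}\Big).
\end{equation}
\end{theorem}

If $\mu=1$, the conservation laws give \eqref{eq:K} with $s_0=1$. Thus \emph{every} smooth solution of the defocusing equation with a potential satisfying \eqref{eq:V} has polylogarithmic Sobolev growth and uniformly bounded derivatives. For $\mu=-1$ the same holds for every $H^1$-bounded smooth solution. Estimate \eqref{eq:gevrey} needs no extra regularity of the datum, and it has the following consequence.

\begin{corollary}\label{cor:bubbles}
Let $V=0$, let $\sup_{t\ge0}\|u(t)\|_{H^1}\le K$, and let $t_n\to\infty$. Along a subsequence,
\[
 u(t_n)=\sum_{j=1}^J\phi^j(\cdot-x_n^j)+r_n,\qquad \|r_n\|_p\to0\quad(2<p<6),
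\]
where $0\le J\le CK^2$ with $C$ absolute, $|x_n^j-x_n^k|\to\infty$ for $j\ne k$, and each $\phi^j\in H^1$ is a Gevrey function.
\end{corollary}

At low regularity, the same estimate gives almost conservation for exponentially long times throughout the subcritical range.

\begin{theorem}\label{thm:rough}
Let $\mu=1$, let $V$ satisfy \eqref{eq:V}, and let $\frac12<s\le1$ and $\phi\in H^9$. There are $c=c(s)>0$ and constants $C,\eps_0>0$, depending on $s,V,\phi$, such that the following holds. If $\|u_0-\phi\|_{H^s}\le\eps\le\eps_0$, then the solution exists for $|t|\le\exp(\eps^{-c})$, and for each such $t$ there is $y(t)\in H^1$ with
\[
 \|u(t)-y(t)\|_{H^s}\le C\eps,\qquad
 |E(y(t))-E(\phi)|+|M(y(t))-M(\phi)|\le C\eps^{1/2}.
\]
\end{theorem}

In particular, suppose that $\phi$ belongs to a set $\mathcal G$ of ground states that is stable in the variational sense of Cazenave and Lions \cite{CL}: convergence of mass and energy to those of $\phi$ implies convergence to $\mathcal G$ in $H^1$. Then $u(t)$ stays close to $\mathcal G$ in $H^s$ for $|t|\le\exp(\eps^{-c})$.

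\begin{remark}
We do not prove the endpoint conjecture recalled in \cite{SZ}, that all $\dot H^{1/2}$ data scatter when $\mu=1$ and $V=0$. Our argument uses both finite mass and $s_0>\frac12$. We also do not know whether the logarithm in \eqref{eq:growth} can be removed. The value of $\theta$ has not been optimized.
\end{remark}

\subsection{Proof strategy}
The long-time induction on frequency is taken from \cite{Dod,SZ}. Separating the recent past from the remote past by the dispersive estimate is classical \cite{GV,T04}. The additional ingredient is a nonlinear majorant argument that combines the two.

\noindent\textbf{1. Unit time intervals.} Let $b_H(j)$ be the size of the nonlinearity at frequencies above $H$ on the $j$th unit interval. In $L^6+L^8$, the solution is controlled by its free part and by the convolution of $b_H$ with a summable sequence. This relation can be used in both $\ell^2$ and $\ell^\infty$.

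\noindent\textbf{2. Frequency recurrence.} Two factors of frequency at most $L$ change the frequency of the third by at most $2L$, and local smoothing makes this term small. A jump of size $\kappa\ge L$ requires a second factor of frequency at least $\kappa$, which contributes a positive power of its own size.

\noindent\textbf{3. The majorant.} The function $m_H=Ae^{-(H/H_0)^\theta}$ is a supersolution of the resulting recurrence. The excess $(b_H-m_H)_+$ then satisfies a \emph{linear} inequality with small coefficients. Its $\ell^2$ norm is therefore bounded by the datum, independently of $T$. Only the stretched exponential $m_H$ accumulates in time.

\subsection{Organization}
Section~\ref{sec:prelim} collects standard estimates, and Section~\ref{sec:unit} proves the bounds on unit intervals. Section~\ref{sec:induction} carries out the induction. Theorem~\ref{thm:main} and Corollary~\ref{cor:bubbles} are proved in Section~\ref{sec:growth}, and Theorem~\ref{thm:rough} in Section~\ref{sec:energy}.

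\subsection{Notation}
We write $S(t)=e^{\ii t\Delta}$, $F(u)=|u|^2u$ and $G(u)=Vu+\mu F(u)$. For real $H\ge1$, $\Pi_{\le H}$ is the sharp Fourier projection onto $[-H,H]^3$. We put $\Pi_{>H}=1-\Pi_{\le H}$, $f_{\le H}=\Pi_{\le H}f$ and $f_{>H}=\Pi_{>H}f$. By M.~Riesz's theorem, these operators are bounded on $L^p$ for $1<p<\infty$, uniformly in $H$. A function has \emph{frequency at most $H$} if its Fourier support lies in $[-H,H]^3$. This property is preserved by conjugation, and the bounds add under multiplication.

Sums over frequencies run over powers of two, and $Q$ denotes a unit lattice cube. The letter $C$ denotes constants depending only on $\chi$, $s_0$, and the exponent $s$ or $r$ under consideration. The symbol $C_K$ denotes a constant of the form $CK^C$. Finally,
\begin{equation}\label{eq:exponents}
 \delta=s_0-\frac12,\qquad \rho=\frac{\delta}{12(2+\delta)},\qquad \theta=\frac\rho4 .
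\end{equation}

\section{Preliminary estimates}\label{sec:prelim}
\subsection{Function spaces and the potential}
Set
\[
 X=L^6+L^8,\qquad Y=L^{6/5}\cap L^{8/7},\qquad Z=L^{8/3}\cap L^3 .
\]
H\"older's inequality and Sobolev embedding give
\begin{equation}\label{eq:holder}
 \|Wz\|_Y\le C\|W\|_{L^{4/3}\cap L^{3/2}}\|z\|_X,\qquad
 \|fgz\|_Y\le C\|f\|_Z\|g\|_Z\|z\|_X,
\end{equation}
and
\begin{equation}\label{eq:sobolev}
 \|f\|_Z\le C\|f\|_{H^{s_0}},\qquad \|f_{>\kappa}\|_Z\le C\kappa^{-\delta}\|f\|_{H^{s_0}}.
\end{equation}
Applying Bernstein's inequality to the pieces $V^{2\kappa}-V^\kappa$ in \eqref{eq:V}, we see that $V$ has bounded derivatives of all orders and that
\begin{equation}\label{eq:Vtail}
 \|V\|_{L^1\cap L^\infty}\le CK,\qquad \|V-V^\kappa\|_{L^1\cap L^\infty}\le CKe^{-\kappa^{1/4}}.
\end{equation}

\subsection{Strichartz and local smoothing estimates}
We use the dispersive estimate $\|S(t)f\|_p\le C|t|^{-3(\frac12-\frac1p)}\|f\|_{p'}$ for $2\le p\le\infty$. We also use the endpoint Strichartz estimate \cite{KT}: if $(\ii\partial_t+\Delta)w=g_1+g_2$ on an interval containing $t_0$, then
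\begin{equation}\label{eq:strichartz}
 \|w\|_{L^\infty_tL^2_x\cap L^2_tL^6_x}\le C\big(\|w(t_0)\|_2+\|g_1\|_{L^1_tL^2_x}+\|g_2\|_{L^2_tL^{6/5}_x}\big).
\end{equation}
The local smoothing estimate \cite{CS,Sj,Vega} is
\begin{equation}\label{eq:smoothing}
 \sup_Q\|S(t)f_{>H}\|_{L^2(\R\times Q)}\le CH^{-1/2}\|f\|_2 .
\end{equation}
To verify it, split $f_{>H}$ into six pieces on which $\pm\xi_i>H$. For each fixed $x_i$, apply Plancherel's theorem in $t$ and the other two spatial variables.

\subsection{Preliminary bounds for the solution}
Until the end of Section~\ref{sec:growth}, $u$ satisfies \eqref{eq:K}. Divide $[0,T]$ into $n=\lfloor T\rfloor$ equal consecutive intervals $I_0,\dots,I_{n-1}$. Their length lies in $[1,2]$.

\begin{lemma}\label{lem:coarse}
For every $j$ and every $L\ge1$,
\begin{equation}\label{eq:coarse}
 \|u\|_{L^2(I_j;L^6)}\le C_K,\qquad \|\partial_tu_{\le L}\|_{L^\infty_tL^2_x}\le C_KL^2.
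\end{equation}
If $W$ is one of $V^L$, $|u_{\le L}|^2$ and $u_{\le L}^2$, then
\begin{equation}\label{eq:amalgam}
 \|Wz\|_{L^2(I_j;Y)}\le C_KL^8\sup_Q\|z\|_{L^2(I_j\times Q)}.
\end{equation}
\end{lemma}
\begin{proof}
We have $|F(u)|\le2|u_{\le R}|^2|u|+2|u_{>R}|^2|u|$. Split $F(u)$ accordingly and use \eqref{eq:strichartz}, \eqref{eq:sobolev} and Bernstein's inequality:
\[
 \|u\|_{L^2(I_j;L^6)}\le CK^3R^3+CK^2R^{-2\delta}\|u\|_{L^2(I_j;L^6)}.
\]
The choice $R=C_K$ allows us to absorb the last term. Since $\|G(u)\|_1\le C_K$, the equation and Bernstein's inequality give the second bound in \eqref{eq:coarse}.

For \eqref{eq:amalgam}, sum over cubes and use H\"older's inequality on each. It then suffices to show that $\sum_Q\sup_{I_j\times Q}|W|\le C_KL^8$. For $W=V^L$ this follows from $W^{3,1}(Q)\subset L^\infty(Q)$. For $g=u_{\le L}$, we have
\[
 \sum_Q\sup_{I_j\times Q}|g|^2\le C\int_{I_j}\big(\|g\|_{H^2}^2+\|\partial_tg\|_{H^2}^2\big)\dd t\le C_KL^8.\qedhere
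\]
\end{proof}

\section{Estimates on unit time intervals}\label{sec:unit}
For $H\ge1$, define the following sequences indexed by $0\le j<n$:
\begin{align*}
 a_H(j)&=\|u_{>H}\|_{L^2(I_j;X)},& b_H(j)&=\|\Pi_{>H}G(u)\|_{L^2(I_j;Y)},\\
 c_H(j)&=\sup_Q\|u_{>H}\|_{L^2(I_j\times Q)},& \ell_H(j)&=\|S(t)\Pi_{>H}u_0\|_{L^2(I_j;L^6)}.
\end{align*}
Put $\Lambda(H)=\|\Pi_{>H}u_0\|_2$. By \eqref{eq:holder}, \eqref{eq:strichartz} and Lemma~\ref{lem:coarse},
\begin{equation}\label{eq:trivial}
 a_H+b_H\le C_K,\qquad a_{H'}\le Ca_H\quad(H'\ge H),\qquad \|\ell_H\|_{\ell^2}\le C\Lambda(H).
\end{equation}

\subsection{Propagation between intervals}
Write
\[
 (k*b)(j)=\sum_{0\le i\le j}(1+j-i)^{-17/16}b(i).
\]
This operation is bounded on $\ell^2$ and on $\ell^\infty$, uniformly in $n$.

\begin{lemma}\label{lem:linear}
For $H\ge1$,
\begin{equation}\label{eq:linear}
 a_H\le\ell_H+C\,k*b_H,\qquad c_H\le\ell_H+CH^{-1/72}\,k*b_H .
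\end{equation}
Moreover, for $0\le t\le T$,
\begin{equation}\label{eq:fixedtime}
 \|u_{>H}(t)\|_2\le\Lambda(H)+C\|b_H\|_{\ell^2},\qquad
 \|u_{>H}(t)\|_{L^2+L^8}\le\Lambda(H)+C\|b_H\|_{\ell^\infty}.
\end{equation}
\end{lemma}
\begin{proof}
On $I_j$ we have $u_{>H}=S(t)\Pi_{>H}u_0-\ii\sum_{i\le j}D_i$, where
\[
 D_i(t)=\int_{I_i\cap[0,t]}S(t-t')\Pi_{>H}G(u(t'))\dd t' .
\]
Strichartz and the dispersive estimate with $p=8$ give
\begin{equation}\label{eq:Di}
 \|D_i\|_{L^\infty_tL^2_x\cap L^2_tL^6_x}\le Cb_H(i),\qquad
 \|D_i\|_{L^\infty(I_j;L^8)}\le C(j-i)^{-9/8}b_H(i)\quad(j-i\ge2).
\end{equation}
These imply the bound for $a_H$ and the second bound in \eqref{eq:fixedtime}. The first bound in \eqref{eq:fixedtime} is \eqref{eq:strichartz} on $[0,T]$.

We next claim that
\begin{equation}\label{eq:Dlocal}
 \|D_i\|_{L^2(I_j\times Q)}\le CH^{-1/4}b_H(i)\qquad(i\le j).
\end{equation}
If $i<j$, then $D_i$ is a free wave on $I_j$, and \eqref{eq:smoothing} applies. If $i=j$, divide $I_j$ into $\nu=\lceil H^{1/2}\rceil$ equal intervals $J$ with left endpoints $t_J$. On $J$,
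\[
 D_j(t)=S(t-t_J)D_j(t_J)+\int_{t_J}^tS(t-t')\Pi_{>H}G(u(t'))\dd t'.
\]
In $L^2(J\times Q)$, the first term is at most $CH^{-1/2}b_H(j)$. The second is at most $C\nu^{-1/2}\|\Pi_{>H}G(u)\|_{L^2(J;L^{6/5})}$. Square summation over $J$ gives $C(\nu^{1/2}H^{-1/2}+\nu^{-1/2})b_H(j)$, which proves \eqref{eq:Dlocal}.

For $j-i\ge2$, combine \eqref{eq:Dlocal} with \eqref{eq:Di}, using
\[
 \min\{H^{-1/4},(j-i)^{-9/8}\}\le H^{-1/72}(j-i)^{-17/16}.
\]
Summing over $i$ proves the bound for $c_H$.
\end{proof}

\subsection{The second high-frequency factor}
The next lemma converts smallness of $a_\kappa(j)$ into smallness of a coefficient in \eqref{eq:holder}.

\begin{lemma}\label{lem:second}
For $\kappa\ge1$,
\begin{equation}\label{eq:second}
 \|u_{>\kappa}\|_{L^\infty(I_j;Z)}\le C_K\kappa^{-\delta/2}a_\kappa(j)^\rho .
\end{equation}
\end{lemma}
\begin{proof}
Let $w=\Pi_{\le2\kappa}u_{>\kappa}$ and $a=a_\kappa(j)$. By Bernstein's inequality and \eqref{eq:coarse},
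\[
 \|w\|_{L^2(I_j;L^8)}\le C\kappa a,\qquad \|\partial_tw\|_{L^\infty_tL^8_x}\le C_K\kappa^4 .
\]
Since $|I_j|\ge1$ and $a\le C_K$, the fundamental theorem of calculus gives
\[
 \sup_{I_j}\|w\|_8^2\le\int_{I_j}\big(\|w\|_8^2+2\|w\|_8\|\partial_tw\|_8\big)\dd t\le C_K\kappa^5a .
\]
Interpolate with $\|w\|_2\le K$. The $L^8$ norm has weight $\frac13$ for $L^{8/3}$ and weight $\frac49$ for $L^3$, so
\[
 \sup_{I_j}\|w\|_Z\le C_K\kappa^2a^{1/6}.
\]
By \eqref{eq:sobolev}, we also have $\|w\|_Z\le CK\kappa^{-\delta}$. Take the geometric mean of these two bounds, with weight $\delta/(4+2\delta)$ on the first. This gives \eqref{eq:second} with $w$ in place of $u_{>\kappa}$. Apply this at the frequencies $2^i\kappa$, $i\ge0$, and sum using \eqref{eq:trivial}.
\end{proof}

\section{Nonlinear estimates and frequency induction}\label{sec:induction}
\subsection{The frequency-localized nonlinearity}
For $\kappa\le H/4$, define
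\[
 H(\kappa)=\begin{cases}H-4\kappa,&\kappa\le H/8,\\ \kappa,&H/8<\kappa\le H/4.\end{cases}
\]
Then
\begin{equation}\label{eq:concave}
 H(\kappa)\ge\max\{\kappa,H/8\},\qquad H(\kappa)^\theta+\rho\kappa^\theta\ge H^\theta .
\end{equation}
Indeed, in the first case $H^\theta-H(\kappa)^\theta\le4\theta\kappa H(\kappa)^{\theta-1}\le\rho\kappa^\theta$. In the second case $H^\theta\le8^\theta\kappa^\theta\le(1+4\theta)\kappa^\theta$, since $\theta\le\frac13$.

\begin{proposition}[Frequency recurrence]\label{prop:rec}
Let $L\ge1$ be dyadic and let $H\ge16L$. Pointwise in $j$,
\begin{equation}\label{eq:rec}
 b_H\le C_KL^8c_{H-2L}
 +C_K\sum_{L\le\kappa\le H/4}\kappa^{-\delta/2}\big(a_\kappa^\rho+e^{-\kappa^\theta}\big)a_{H(\kappa)}
 +C_KH^{-\delta/2}e^{-H^\theta}.
\end{equation}
Here $C_K$ is independent of $L$, $H$ and $T$.
\end{proposition}
\begin{proof}
Let $\kappa_*\in(H/8,H/4]$ be dyadic. Every smaller dyadic $\kappa$ satisfies $\kappa\le H/8$.

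\emph{Step 1: The cubic term.} Let
\[
 \Gamma_\kappa=F(u_{\le\kappa})+2|u_{\le\kappa}|^2u_{>\kappa}+u_{\le\kappa}^2\overline{u_{>\kappa}}
\]
be the part of $F(u)$ containing at most one factor of frequency above $\kappa$. Then
\[
 F(u)=\Gamma_L+\sum_{L\le\kappa<\kappa_*}(\Gamma_{2\kappa}-\Gamma_\kappa)+\big(F(u)-\Gamma_{\kappa_*}\big).
\]
In $\Pi_{>H}\Gamma_L$, the term $F(u_{\le L})$ vanishes and $u_{>L}$ may be replaced by $u_{>H-2L}$. By \eqref{eq:amalgam}, this contributes at most $C_KL^8c_{H-2L}$.

For $\kappa<\kappa_*$, write $u=u_{\le\kappa}+w+u_{>2\kappa}$ with $w=\Pi_{\le2\kappa}u_{>\kappa}$. The difference $\Gamma_{2\kappa}-\Gamma_\kappa$ consists of the monomials with at most one factor $u_{>2\kappa}$ and at least two factors from $\{w,u_{>2\kappa}\}$, up to conjugation. Those without $u_{>2\kappa}$ have frequency at most $6\kappa<H$ and are annihilated by $\Pi_{>H}$. Each remaining monomial contains $u_{>2\kappa}$, $w$, and a third factor of frequency at most $2\kappa$. Under $\Pi_{>H}$, we may therefore replace $u_{>2\kappa}$ by $u_{>H-4\kappa}$. Now \eqref{eq:holder}, \eqref{eq:sobolev} and \eqref{eq:second} give
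\[
 \|\Pi_{>H}(\Gamma_{2\kappa}-\Gamma_\kappa)\|_{L^2(I_j;Y)}\le C_K\kappa^{-\delta/2}a_\kappa(j)^\rho a_{H-4\kappa}(j).
\]
Every monomial of $F(u)-\Gamma_{\kappa_*}$ has two factors $u_{>\kappa_*}$. The same estimates bound its contribution by $C_K\kappa_*^{-\delta/2}a_{\kappa_*}^{1+\rho}$, which is the last term of the sum in \eqref{eq:rec}.

\emph{Step 2: The potential.} Write
\[
 V=V^L+\sum_{L\le\kappa<\kappa_*}(V^{2\kappa}-V^\kappa)+(V-V^{\kappa_*}).
\]
The first term has frequency at most $2L$, so it contributes $C_KL^8c_{H-2L}$ as above. The summand has frequency at most $4\kappa$. By \eqref{eq:holder} and \eqref{eq:Vtail}, it contributes at most $C_Ke^{-\kappa^{1/4}}a_{H-4\kappa}$. By \eqref{eq:coarse}, the last term contributes at most $C_Ke^{-(H/8)^{1/4}}$. Since $\theta<\frac14$, all of these are bounded by the right side of \eqref{eq:rec}.
\end{proof}

\subsection{Frequency induction}
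For $r\ge1$ and dyadic $H\ge1$, define the envelope of the datum by
\begin{equation}\label{eq:omega}
 \omega(H)=H^{-r}+\sum_{1\le H'\le H}(H'/H)^r\Lambda(H').
\end{equation}

\begin{proposition}[Uniform high-frequency bound]\label{prop:main}
Fix $r\ge1$. There are $1\le A,H_0\le C_K$, independent of $T$, such that
\[
 m_H=Ae^{-(H/H_0)^\theta},\qquad \beta_H=(b_H-m_H)_+
\]
satisfy
\begin{equation}\label{eq:main}
 \sup_{H'\ge H}\|\beta_{H'}\|_{\ell^2}\le C_K\,\omega(H)
\end{equation}
for every dyadic $H\ge1$.
\end{proposition}
\begin{proof}
By \eqref{eq:trivial}, we can choose $1\le A\le C_K$ with $b_H\le A/3$ for all $H$. Let $L$ be dyadic and let $H_0\ge16L$. We choose both in Step 2; until then $C_K$ is independent of them. Note that $\beta_H=0$ for $H\le H_0$.

\emph{Step 1: Subtract the majorant.} Put $\gamma_H=\ell_H+k*\beta_H$. Since $b_H\le m_H+\beta_H$, Lemma~\ref{lem:linear} gives
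\begin{equation}\label{eq:split}
 a_H\le C(m_H+\gamma_H),\qquad c_H\le\ell_H+CH^{-1/72}(m_H+\gamma_H).
\end{equation}
Let $H>H_0$ and $L\le\kappa\le H/4$. By \eqref{eq:concave} and $2L\le H_0$,
\[
 m_\kappa^\rho\,m_{H(\kappa)}\le A^\rho m_H,\qquad m_{H-2L}\le e\,m_H .
\]
Also $e^{-\kappa^\theta}\le m_\kappa^\rho$ and $e^{-H^\theta}\le m_H$. For $x\ge0$ and $m>0$ we have $x^\rho\le m^\rho+m^{\rho-1}x$. Hence
\[
 a_\kappa^\rho+e^{-\kappa^\theta}\le C\big(m_\kappa^\rho+m_\kappa^{\rho-1}\gamma_\kappa\big),
\]
and the left side is also at most $C_K$. Insert $a_{H(\kappa)}\le C(m_{H(\kappa)}+\gamma_{H(\kappa)})$. Use the first of these two bounds on $m_{H(\kappa)}$ and the second on $\gamma_{H(\kappa)}$. Since $m_{H(\kappa)}\le m_\kappa$, we have $m_\kappa^{\rho-1}m_{H(\kappa)}\le m_{H(\kappa)}^\rho$. We obtain
\begin{equation}\label{eq:linearize}
 \big(a_\kappa^\rho+e^{-\kappa^\theta}\big)a_{H(\kappa)}
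 \le C_K\big(m_H+\gamma_{H(\kappa)}+d_H\gamma_\kappa\big),\qquad
 d_H=e^{-\rho(H/8H_0)^\theta}.
\end{equation}
Set
\[
 \eta=C_K\big(L^{-\delta/2}+L^8H_0^{-1/72}\big),
\]
with a sufficiently large $C_K$. Substitute \eqref{eq:split} and \eqref{eq:linearize} in \eqref{eq:rec}. The terms containing no $\gamma$ or $\ell$ add up to at most $\eta m_H$. Thus, if $\eta\le1$,
\begin{equation}\label{eq:beta}
 \beta_H\le C_KL^8\big(\ell_{H-2L}+H_0^{-1/72}\gamma_{H-2L}\big)
 +C_K\sum_{L\le\kappa\le H/4}\kappa^{-\delta/2}\big(\gamma_{H(\kappa)}+d_H\gamma_\kappa\big).
\end{equation}

\emph{Step 2: Close the linear inequality.} Let $B(H)=\sup_{H'\ge H}\|\beta_{H'}\|_{\ell^2}$. This is nonincreasing, and it is finite because there are finitely many intervals. By \eqref{eq:trivial} and Young's inequality,
\[
 \|\gamma_H\|_{\ell^2}\le C(\Lambda(H)+B(H)).
\]
Take $\ell^2$ norms in \eqref{eq:beta}, and use $H(\kappa)\ge H/8$ and $\Lambda\le K$. For $H\ge8$ we get
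\begin{equation}\label{eq:B}
 B(H)\le C_KL^8\Lambda(H/8)+\eta B(H/8)+\eta\,d_H\big(K+B(1)\big).
\end{equation}
The supremum on the left is justified because the right side is nonincreasing in $H$ and $\beta_{H'}=0$ for $H'\le H_0$.

Choose first $L$ and then $H_0$ so that $\eta\le8^{-r-1}$. Both can be taken of size at most $C_K$. Since $B(1)=B(8)$, \eqref{eq:B} with $H=8$ gives $B(1)\le C_K$. Also $d_H\le C_KH^{-r}$. Therefore
\[
 B(H)\le C_K\Lambda(H/8)+8^{-r-1}B(H/8)+C_KH^{-r},\qquad H\ge8.
\]
Iterate this inequality until the argument falls below $8$, and then use $B(1)\le C_K$. This proves \eqref{eq:main}.
\end{proof}

By Lemma~\ref{lem:linear}, Proposition~\ref{prop:main} implies that, for dyadic $H\ge1$,
\begin{align}
 \sup_{[0,T]}\|u_{>H}\|_2+\|a_H\|_{\ell^2}&\le C_K\omega(H)+CT^{1/2}m_H,\label{eq:L2}\\
 \sup_{[0,T]}\|u_{>H}\|_{L^2+L^8}&\le C_K\omega(H)+Cm_H.\label{eq:L8}
\end{align}

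\section{Sobolev growth and asymptotic regularity}\label{sec:growth}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $r=s+1$. We have $\sum_{H\ge1}H^{2s}\Lambda(H)^2\le C\|u_0\|_{H^s}^2$, so Young's inequality gives
\begin{equation}\label{eq:omegasum}
 \sum_{H\ge1}H^{2s}\omega(H)^2\le C\big(1+\|u_0\|_{H^s}^2\big).
\end{equation}

\emph{Step 1: Sobolev norms.} Let $N$ be the least dyadic number with $N\ge H_0(\log(2+T))^{1/\theta}$. For $H\ge N$,
\[
 T^{1/2}m_H\le Ae^{-\frac12(H/H_0)^\theta}.
\]
Use \eqref{eq:K} below $N$ and \eqref{eq:L2} above $N$:
\[
 \|u(t)\|_{H^s}^2\le CK^2N^{2(s-s_0)}+C_K\sum_{H\ge N}H^{2s}\big(\omega(H)^2+e^{-(H/H_0)^\theta}\big).
\]
Together with \eqref{eq:omegasum} and $H_0\le C_K$, this proves \eqref{eq:growth}.

\emph{Step 2: Pointwise bounds.} By \eqref{eq:L8} and \eqref{eq:omegasum},
\[
 \|u_{>H}(t)\|_{L^2+L^8}\le C_K(1+\|u_0\|_{H^s})H^{-s}.
\]
Bernstein's inequality then gives
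\[
 \|\partial^\alpha\Pi_{\le2H}u_{>H}(t)\|_\infty\le C_K(1+\|u_0\|_{H^s})H^{|\alpha|+\frac32-s}.
\]
Sum over $H\ge1$ and add $\|\partial^\alpha u_{\le1}\|_\infty\le CK$. This proves \eqref{eq:Ck}.

\emph{Step 3: The limit $t\to\infty$.} Let $T\to\infty$ through the integers, so that $I_j=[j,j+1]$. The bounds \eqref{eq:trivial} and \eqref{eq:main} are uniform in $T$. Hence $\gamma_H=\ell_H+k*\beta_H$ belongs to $\ell^2(\mathbb N)$ for every $H\ge1$, and in particular it tends to zero. By \eqref{eq:split}, $\limsup_ja_H(j)\le Cm_H$. Lemma~\ref{lem:second} now gives \eqref{eq:gevrey}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bubbles}]
We use the profile decomposition for bounded sequences in $H^1$ \cite{Ger,HK}. Along a subsequence, it provides pairwise diverging translations $x_n^j$ and weak limits $\phi^j$ of $u(t_n,\cdot+x_n^j)$ such that $\sum_j\|\phi^j\|_{H^1}^2\le K^2$ and
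\[
 \lim_{J\to\infty}\limsup_{n\to\infty}\Big\|u(t_n)-\sum_{j\le J}\phi^j(\cdot-x_n^j)\Big\|_p=0,\qquad 2<p<6.
\]
By \eqref{eq:gevrey} and weak lower semicontinuity, $\|\phi^j_{>H}\|_3\le C_Ke^{-H^\theta/C_K}$. Bernstein's inequality and summation in $H$ give
\[
 \|\partial^\alpha\phi^j\|_\infty\le R^{|\alpha|+1}(|\alpha|!)^{1/\theta}
\]
for some $R=R(K)$. Thus each profile is a Gevrey function.

It remains to find an absolute $\eps_1>0$ such that any such limit $\phi$ with $\|\phi\|_{H^1}\le\eps_1$ vanishes. We use a Duhamel formula with no free term, as in \cite{T04,T07}. By Arzel\`a--Ascoli and Rellich, a subsequence of $u(t_n+t,\cdot+x_n)$ converges for each $t\in\R$, weakly in $H^1$ and strongly in $L^4_{\mathrm{loc}}$. The limit $\Phi\in L^\infty_tH^1_x$ solves \eqref{eq:NLS} with $\Phi(0)=\phi$. Uniqueness in $L^\infty_tH^1_x$ and the conservation laws \cite{Caz} give $\sup_t\|\Phi(t)\|_{H^1}\le C\eps_1$ if $\eps_1$ is small.

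Test Duhamel's formula for the translated solutions against a Schwartz function. The free term tends to zero by dispersion. Since $F(u)\in L^\infty_tL^1_x$, the integrand is $O((1+|t-t'|)^{-3/2})$. Dominated convergence yields
\[
 \Phi(t)=-\ii\mu\int_{-\infty}^tS(t-t')F(\Phi(t'))\dd t' .
\]
Apply the dispersive estimate with $p=4$ for $t-t'\le1$ and with $p=8$ for $t-t'>1$. By H\"older's inequality,
\[
 \|\Phi\|_{L^\infty_t(L^4+L^8)}\le C\|F(\Phi)\|_{L^\infty_t(L^{4/3}\cap L^{8/7})}\le C\eps_1^2\|\Phi\|_{L^\infty_t(L^4+L^8)}.
\]
Hence $\Phi=0$ if $\eps_1$ is small, and at most $K^2\eps_1^{-2}$ profiles are nonzero.
\end{proof}

\section{Almost conservation of the modified energy}\label{sec:energy}
In this section $\mu=1$ and $s_0=s$, and constants may also depend on $K$ and $\phi$. We use the modified energy $E(u_{\le N})$, in the spirit of \cite{CKSTT04,CKSTT03}.

\begin{lemma}\label{lem:increment}
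Under \eqref{eq:K}, for dyadic $N\ge16$,
\[
 \int_{I_j}\Big|\frac{\dd}{\dd t}E(u_{\le N})\Big|\dd t\le CN^3\big(a_{N/16}(j)^2+e^{-(N/16)^{1/4}}\big).
\]
\end{lemma}
\begin{proof}
Put
\[
 y=u_{\le N},\qquad z=u_{>N},\qquad \Theta=\Pi_{\le N}(-\Delta y+G(y)),\qquad R=G(u)-G(y).
\]
Then $\ii\partial_ty=\Theta+\Pi_{\le N}R$, so that $|\frac{\dd}{\dd t}E(y)|\le|\langle\Theta,R\rangle|$. Write $a=a_{N/16}(j)$ and $\zeta=e^{-(N/16)^{1/4}}$. All time norms are taken over $I_j$.

\emph{Step 1: The high frequencies of $\Theta$.} The functions $F(u_{\le N/16})$ and $V^{N/16}u_{\le N/16}$ have frequency at most $3N/16$. Subtracting them, and using \eqref{eq:holder}, \eqref{eq:Vtail} and \eqref{eq:coarse}, we obtain
\[
 \|\Pi_{>N/4}G(y)\|_{L^2_tY}\le C(a+\zeta).
\]
Bernstein's inequality gives $\|\Theta_{>N/4}\|_{L^2_tX}\le CN^2(a+\zeta)$. By \eqref{eq:holder}, $\|R\|_{L^2_tY}\le Ca$. Since $X$ and $Y$ are dual to each other and $a\le C$, this part contributes at most $CN^2(a^2+\zeta)$.

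\emph{Step 2: The low frequencies of $\Theta$.} We have $\|\Theta_{\le N/4}\|_{L^2\cap L^6}\le CN^3$. Every monomial in $F(y+z)-F(y)$ contains $z$ or $\bar z$. If its other two factors have frequency at most $N/4$, it is orthogonal to $\Theta_{\le N/4}$. Each remaining term therefore contains two factors bounded by $Ca$ in $L^2_tX$. Place the third factor in $L^\infty_tL^2_x$ and $\Theta_{\le N/4}$ in $L^\infty_t(L^4\cap L^6)$. This gives $CN^3a^2$.

Finally, $V^{N/16}z$ is orthogonal to $\Theta_{\le N/4}$. By \eqref{eq:Vtail}, the term $Vz$ contributes at most $CN^3\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rough}]
By time reversal, it suffices to consider $t\ge0$. Since $V$ is bounded and $\mu=1$, we can fix $K$ so that \eqref{eq:V} holds and
\begin{equation}\label{eq:coercive}
 M(f)\le M(\phi)+1,\quad E(f)\le E(\phi)+1\quad\Longrightarrow\quad\|f\|_{H^1}\le K/4 .
\end{equation}
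The solution with datum $\phi$ is global, with $H^1$ norm at most $K/4$. By continuous dependence in $H^s$, for small $\eps$ the solution $u$ exists on $[0,1]$ and has $H^s$ norm at most $K/2$ there.

Let $c=\theta/8$, and suppose that \eqref{eq:K} holds for some $1\le T\le\exp(\eps^{-c})$. Choose a dyadic $N$ with $\eps^{-1/4}\le N<2\eps^{-1/4}$, and take $r=8$. Since
\[
 \Lambda(H)\le\|\Pi_{>H}(u_0-\phi)\|_2+CH^{-9},
\]
Young's inequality gives
\[
 \sum_{H\ge N/16}H^{2s}\omega(H)^2\le C(\eps^2+N^{2s-16})\le C\eps^2 .
\]
For small $\eps$, our choice of $c$ also ensures that
\[
 T\sum_{H\ge N/16}H^{2s}m_H^2+Te^{-(N/16)^{1/4}}\le\eps^2 .
\]
Thus \eqref{eq:L2} yields
\[
 \sup_{[0,T]}\|u_{>N}\|_{H^s}+\|a_{N/16}\|_{\ell^2}\le C\eps .
\]
Put $y=u_{\le N}$. Summing Lemma~\ref{lem:increment} over $j$ gives
\[
 |E(y(t))-E(y(0))|\le CN^3\eps^2\le C\eps .
\]
Initially,
\[
 \|y(0)-\phi\|_{H^1}\le CN^{1-s}\eps+CN^{-8}\le C\eps^{1/2}.
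\]
Together with conservation of the mass of $u$, these estimates prove the asserted bounds on $[0,T]$.

For small $\eps$, \eqref{eq:coercive} then gives $\|u(t)\|_{H^s}\le K/4+C\eps\le K/2$, which improves \eqref{eq:K}. The local theory and a continuity argument extend the solution and the bounds to $T=\exp(\eps^{-c})$.
\end{proof}

\end{document}
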